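\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\def\Re{{\rm Re\,}}
\def\Aut{{\rm Aut}}
\def\dist{{\rm dist}}

\begin{document}

\title[Cocompact automorphism groups of bounded domains]
{Realizing finitely generated groups as retracts of
cocompact automorphism groups of bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question of which groups can act on a bounded domain in $\C^n$ with compact quotient. We prove that every finitely generated group is a retract of a group acting freely and cocompactly on a bounded domain in $\C^3$. Thus such a group need not be linear or residually finite, and it can contain any given countable group. The domains are coverings of compact quotients of the ball. One such quotient is covered by continuum many inequivalent bounded domains.
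\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\C^n$ be a bounded domain. By a theorem of H.~Cartan \cite{Cartan}, its biholomorphic automorphisms form a Lie group $\Aut(D)$ acting properly on $D$. We say that a discrete subgroup of $\Aut(D)$ \emph{divides} $D$ if it acts freely and the quotient is compact. Which groups divide bounded domains? Must they resemble lattices in Lie groups? For instance, must they be linear?

If no condition is put on the quotient, then many groups are known to occur as $\Aut(D)$. The compact Lie groups were realized by Bedford and Dadok \cite{BD} and by Saerens and Zame \cite{SZ}. Shabat and Tumanov treated the connected linear groups \cite{TS} and then a class of non-linear groups containing all connected semisimple ones \cite{ST}. See \cite{Kan,W1,W2} for realizations on complex manifolds. In these constructions the quotient is not compact.

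Compactness of the quotient is a strong restriction. The classical examples are the symmetric domains, the universal covers of Kodaira fibrations (see \cite{Griffiths}), and components of Kleinian groups. A domain with a compact quotient is the ball if its boundary is $C^2$ \cite{Wong,Rosay,Zimmer}. It is symmetric if it is convex \cite{Frankel} or semialgebraic \cite{OpenAI}. In dimension one the dividing group is always linear \cite{Maskit1}. An abelian group never divides a bounded domain \cite{LS}, so not every finitely generated group can occur.

In this paper we show that every finitely generated group does occur as a \emph{retract}, already in dimension three. Recall that a subgroup is a retract if there is a homomorphism of the whole group onto it that fixes its elements. We prove that \emph{for every finitely generated group $G$ there is a bounded domain $D\subset\C^3$ such that a subgroup of finite index in $\Aut(D)$ divides $D$ and has $G$ as a retract} (Theorem \ref{Main}). Hence a dividing group can contain any countable group (Corollary \ref{Countable}), and a single compact manifold can be covered by continuum many inequivalent bounded domains (Corollary \ref{Continuum}). Taking products with balls gives dividing groups with retract $G$ in every dimension $n\ge3$. Our domains are not simply connected, and we do not know what happens in dimension two.

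As in \cite{ST}, a complex manifold is of \emph{bounded type} if it is biholomorphic to a bounded domain, and the task is to show that a certain covering space has this property. Here the covering is $\B/N$, where $\B\subset\C^3$ is the ball and $N$ is a normal subgroup of a cocompact lattice. We build it from $\B$ by infinitely many surgeries. Each intermediate manifold extends slightly beyond its boundary, and we embed the next one into this extension.

Several of the tools are borrowed. The surgery is Klein combination \cite{Maskit2}, organized like the windmill argument of \cite{DGO}. The gluing adapts Forstneri\v c's splitting lemma \cite{Forstneric}. Exposing boundary points goes back to \cite{FW,DFW}, and $L^2$ methods on coverings to \cite{GHS,Larusson}. The lattice is due to Deligne and Mostow \cite{DM}, and the use of forgetful maps follows Deraux \cite{Deraux}. Separability is used to widen collars as in \cite{GH}.

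Here is the plan of the paper. Section 2 contains a criterion for bounded type and a gluing result. In Section 3, we find a lattice that retracts onto a Schottky group. In Section 4, we describe the pieces inserted by the surgery. In Section 5, we state the main results and deduce them from a proposition on one surgery step. Sections 6 and 7 embed the inserted pieces into $\C^3$, and Section 8 carries out the surgery.

\section{General results}

We will obtain the embedding as an infinite composition.

\begin{prop}\label{Limit}
Let $X$ be a connected Hermitian manifold of dimension $n$, exhausted by open sets $D_0\subset D_1\subset\dots$. Let $D_k$ also be an open subset of a complex manifold $U_k$, where $U_0\subset\C^n$ is open and bounded. Let $h_k:U_k\to U_{k-1}$ be injective and holomorphic. Suppose that for every compact $E\subset X$ there is $l$ such that $h_k(E)\subset D_{k-1}$ for $k>l$ and $\sum_{k>l}\sup_E\dist(h_k(y),y)<\infty$. Then $X$ is of bounded type.
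\end{prop}

\begin{proof}
The maps $f_k=h_1\circ\dots\circ h_k$ are uniformly bounded, so a subsequence converges on $X$ to a bounded holomorphic map $f$. Let $E\subset X$ be compact. If $l$ is large, then all the maps $h_{l+1}\circ\dots\circ h_k$ are uniformly close to the identity on a fixed neighborhood of $E$. So $f=f_l\circ h$ near $E$, where $h$ is injective on $E$ by the Cauchy estimates. Thus $f$ is injective, hence biholomorphic onto its image.
\end{proof}

Let $\psi$ be a smooth real function on a complex manifold $Y$ of dimension $n$. We call $(Y,\psi)$ \emph{$A$-regular up to level $b$} if every point of $\{\psi\le b\}$ is the center of a coordinate unit ball in which $|d\psi|\le A$ and the eigenvalues of $\ddb\psi$ lie in $[A^{-1},A]$. We then measure lengths in the K\"ahler metric $\ddb\psi$.

Choose a maximal $\epsilon$-separated subset of $\{\psi\le b\}$, with $\epsilon$ small in terms of $A$, and join two of its points if their distance is less than $4\epsilon$. We get a graph of bounded valence, which we may assume connected by treating the components separately. Let $d(x,y)$ be the graph distance between the vertices nearest to $x$ and $y$. There is $q=q(n,A)>0$ such that a $d$-ball of radius $m$ contains $O(e^{qm})$ vertices. A partition of unity gives smooth functions $d_x=d(x,\cdot)+O(1)$ with bounded first and second derivatives. It also gives a metric of bounded curvature on $TY$, comparable to $\ddb\psi$.

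\begin{lemma}\label{Dbar}
Let $(Y,\psi)$ be $A$-regular up to level $b$, and let $\nu,m>0$. There are $a=a(n,A,\nu)>0$ and $C=C(n,A,\nu,m)$ with the following property. Let $c\le b$, and let $f$ be a smooth $\db$-closed $(0,1)$-form on $Y_c=\{\psi<c\}$ with values in $\C$ or $TY$. Suppose $|f|\le1$ and $f$ is supported in $\{d(x,\cdot)\le m\}$. Then $\db u=f$ has a solution on $Y_c$ such that
$$
|u(y)|\le Cs^{-n}e^{a(\psi(y)-\psi(x))-\nu d(x,y)}
$$
whenever the ball of radius $s\le1$ about $y$ lies in $Y_c$.
\end{lemma}

\begin{proof}
The K\"ahler metric $\ddb(\psi-\log(c-\psi))$ on $Y_c$ is complete. Regard $f$ as an $(n,1)$-form with values in $\Lambda^nTY$ or $\Lambda^nTY\otimes TY$. Multiply the metric of this bundle by $e^{-\phi}$, where $\phi=2a\psi-2\nu d_x$. For large $a$, the curvature is at least $\ddb\psi\otimes{\rm Id}$ in the sense of Nakano. By the H\"ormander--Demailly theorem (\cite{Demailly}, Chap.~VIII, Theorem 6.1), there is a solution with
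$$
\int|u|^2e^{-\phi}\le\int|f|^2e^{-\phi}\le Ce^{-2a\psi(x)}.
$$
The oscillation of $\phi$ on each chart is bounded. It remains to use the interior estimate $|u(y)|\le C(s^{-n}\|u\|_{L^2}+\sup|f|)$ on the ball about $y$.
\end{proof}

The next result is a version of \cite[Theorem 4.1]{Forstneric} for infinitely many overlaps.

\begin{prop}\label{Split}
Let $(Y,\psi)$ be $A$-regular up to level $0$. Let $O^t$ and $I^t$, $0\le t\le1$, be families of open sets with the following properties.
\begin{itemize}
\item[(a)] $O^t\cup I^t=\{\psi<c_t\}$ with $c_t\le0$. For $s<t$, the $(t-s)/A$-neighborhoods of $O^s$ and $I^s$ lie in $O^t$ and $I^t$ respectively.
\item[(b)] $O^1\cap I^1$ is a disjoint union of open sets $W_j$ on which $\psi\ge-A$. Each $W_j$ has $d$-diameter at most $A$, contains a ball of radius $1/A$, and has holomorphic coordinates $Z$ in which the metric is $A$-equivalent to the Euclidean one.
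\item[(c)] There is a smooth $\chi:O^1\cup I^1\to[0,1]$ with $|d\chi|\le A$ such that, for every $t$, $\chi=1$ near $O^t\setminus I^t$ and $\chi=0$ near $I^t\setminus O^t$.
\end{itemize}
Then there are $a,C>0$, depending only on $n$ and $A$, such that the following holds. If $\Phi:O^1\cap I^1\to\C^n$ is holomorphic and $|\Phi-Z|\le\epsilon\le C^{-1}$, then there are injective holomorphic maps $\alpha:O^0\to O^1$ and $\beta:I^0\to I^1$ with $Z\circ\alpha=\Phi\circ\beta$ on $O^0\cap I^0$. They move each point $y$ by at most $C\epsilon e^{a\psi(y)}$.
\end{prop}

\begin{proof}
Put $W^t=O^t\cap I^t$ and identify its points with their coordinates. Suppose $v=\Phi-Z$ is bounded by $\epsilon$ on $W^t$, and regard $v$ as a vector field. The form $v\db\chi$, extended by zero, is a sum of closed forms on $\{\psi<c_t\}$ supported in the sets $W_j$. Apply Lemma \ref{Dbar} to each of them with $\nu=q+1$. By (b), the sum $u$ of the solutions converges, and $|u|\le Cs^{-n}\epsilon e^{a\psi}$ on $O^{t-s}\cup I^{t-s}$.

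The fields $u+(1-\chi)v$ and $u-\chi v$ are holomorphic on $O^t$ and $I^t$ respectively. They satisfy the same bound, and their difference is $v$. If $s^{-n-1}\epsilon$ is small, then their time-one maps $\alpha_1$ and $\beta_1$ are defined on $O^{t-2s}$ and $I^{t-2s}$, and the Cauchy estimates give
$$
|\alpha_1^{-1}\circ\Phi\circ\beta_1-Z|\le Cs^{-2n-1}\epsilon^2
\quad\text{on } W^{t-4s}.
$$
We start with $t=1$ and repeat this step with $s=2^{-j-3}$, $j=1,2,\dots$. For small $\epsilon$ the errors decrease faster than any geometric sequence. The compositions $\alpha_1\circ\dots\circ\alpha_j$ and $\beta_1\circ\dots\circ\beta_j$ are defined on $O^{1/2}$ and $I^{1/2}$ and move points by at most $C\epsilon e^{a\psi}$. A subsequence converges to a pair $\alpha,\beta$ with $\alpha=\Phi\circ\beta$. These maps are injective on $O^0$ and $I^0$ by the Cauchy estimates.
\end{proof}

\section{A lattice with a free retract}

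From now on $\B$ is the unit ball in $\C^3$ with the metric $\omega=-\ddb\log(1-|x|^2)$. A subgroup $F\subset\Aut(\B)$ will be called a \emph{planar Schottky group} if it preserves a complex geodesic $\Delta$ and acts on it faithfully as a free Fuchsian group of finite rank, without parabolic elements and with planar quotient. We write $\Lambda\subset\partial\Delta$ for its limit set and $\cC\subset\Delta$ for the convex hull of $\Lambda$. Then $\cC/F$ is compact.

\begin{prop}\label{Lattice}
For every $m\ge2$ there is a torsion-free cocompact lattice $\Gamma_1\subset\Aut(\B)$ that retracts onto a planar Schottky subgroup $F$ of rank $m$.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the space of distinct points $y_0,\dots,y_5\in\CP^1$ modulo projective maps. Give the points the weights $\mu=(1,3,3,3,3,3)/8$. The numbers $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ are integers, and no partial sum of the weights equals 1. By \cite[Theorems 10.19 and 11.4]{DM}, there is a cocompact lattice $\Gamma_\mu$ such that $\B/\Gamma_\mu$ is the space of stable configurations, in which points of total weight less than 1 may coincide. The projection from $\B$ is a regular covering over $\mathcal M$. It is ramified to order $k_{ij}$ over the divisor $\{y_i=y_j\}$, whose preimage is a union of complex hyperplanes. Since $\B$ is simply connected, $\Gamma_\mu$ is the quotient of $\pi_1(\mathcal M)$ by the $k_{ij}$-th powers of the loops around these divisors.

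Forgetting $y_0$ and $y_5$ maps $\mathcal M$ onto the thrice punctured sphere. The loop around $\{y_i=y_j\}$ goes to a loop around a puncture if $1\le i,j\le4$, in which case $k_{ij}=4$. Otherwise it goes to a trivial loop. We obtain a homomorphism from $\Gamma_\mu$ onto the hyperbolic triangle group of type $(4,4,4)$. The stable configurations with $y_0=y_1$ and $y_5=y_2$ are covered by a complex geodesic $\Delta$. Every loop in the thrice punctured sphere lifts to this locus and can be pushed off it into $\mathcal M$. Hence the stabilizer of $\Delta$ also maps onto the triangle group.

The triangle group contains a surface group of finite index, which maps onto a non-abelian free group. So there are a torsion-free subgroup $\Gamma_0\subset\Gamma_\mu$ of finite index, a homomorphism $\phi$ from $\Gamma_0$ to a free group of finite rank, and elements $a,b\in\Gamma_0$ preserving $\Delta$ whose images do not commute. They act on $\Delta$ as hyperbolic elements with no common fixed point. For large $k$, the axes of $b^{ik}ab^{-ik}$, $1\le i\le m$, have disjoint closures. For large $l$, the elements $b^{ik}a^lb^{-ik}$ then generate a planar Schottky group $F$. Since $\phi(a)$ and $\phi(b)$ are free generators of a subgroup, $\phi$ is injective on $F$. By M.~Hall's theorem \cite{Hall}, $\phi(F)$ is a free factor of a subgroup $H$ of finite index in the free group. Then $\Gamma_1=\phi^{-1}(H)$ retracts onto $F$.
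\end{proof}

We fix $\Gamma_1$ and $F$.

\begin{lemma}\label{Wide}
For every $R>0$ there is a subgroup $\Gamma\subset\Gamma_1$ of finite index that contains $F$ and satisfies
\begin{equation}\label{Sep}
\dist(\gamma\cC,\cC)\ge R\quad\text{for all }\gamma\in\Gamma\setminus F.
\end{equation}
\end{lemma}

\begin{proof}
Since $\cC/F$ is compact, the elements of $\Gamma_1\setminus F$ violating \eqref{Sep} form finitely many double cosets $F\gamma_iF$. A retract of a residually finite group is an intersection of subgroups of finite index. So we can choose $\Gamma\supset F$ missing all $\gamma_i$.
\end{proof}

\section{Coverings of a Schottky quotient}

We fix a normal subgroup $N_0\subset F$ and put
$$
V=\B/N_0,\qquad \overline V=(\overline\B\setminus\Lambda)/N_0.
$$
If $N_0$ has infinite index, then $\overline V$ is not compact.

The complement in $\CP^3$ of the line polar to $\Delta$ is a vector bundle of rank two over $\CP^1\supset\Delta$, and $F$ acts on it by bundle automorphisms. Let $S$ be a small neighborhood of the compact bordered surface $(\overline\Delta\setminus\Lambda)/F$ in $(\CP^1\setminus\Lambda)/F$. It is planar, so we regard it as a bounded domain in $\C$. The quotient bundle is holomorphically trivial over the open surface $S$. Thus $(\overline\B\setminus\Lambda)/F$ is a compact, smoothly bounded, strongly pseudoconvex domain in $S\times\C^2$ with convex fibers.

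Let $\pi:\widetilde S\to S$ be the covering corresponding to $N_0$. Then $\overline V\subset\widetilde S\times\C^2$. Let $r_V$ be the lift of a strictly plurisubharmonic defining function of $(\overline\B\setminus\Lambda)/F$. We call the sets $\{r_V<\epsilon\}$, for small $\epsilon>0$, \emph{collars} of $V$. Lemma \ref{Dbar} applies to them with $\psi=r_V$, which is bounded.

We will use the Siegel domain
$$
\cS=\{z=(z_1,z')\in\C\times\C^2:Q(z)<0\},\qquad Q(z)=|z'|^2-\Re z_1,
$$
with the metric $\omega=-\ddb\log(-Q)$. Its automorphisms fixing infinity have the form $H\circ\delta_s$, where $H$ is an affine map preserving $Q$, and $\delta_s(z)=(sz_1,\sqrt s\,z')$. Given $\xi\in\partial\B$, choose unitary coordinates $x$ in which $\xi=(1,0,0)$, and put
$$
\zeta=\Big(\frac{1-x_1}{1+x_1},\frac{x'}{1+x_1}\Big),\qquad
z=z^\xi=\Big(\frac1{\zeta_1},\frac{\zeta'}{\zeta_1}\Big).
$$
Then $z$ maps $\B$ onto $\cS$ and $\xi$ to infinity, and $Q(z)=(|\zeta'|^2-\Re\zeta_1)/|\zeta_1|^2$.

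Fix a compact set $\Xi\subset\partial\B\setminus\Lambda$ that meets every $F$-orbit. We regard $\xi\in\Xi$ also as a point of $\overline V$, with the local chart $\zeta$. On a collar, an inequality $|z_1|\ge L$ with large $L$ will refer only to the points of this chart. On $\overline V$ it defines a small neighborhood of $\xi$.

The function $\log|z_1|$ is pluriharmonic on $\cS$. Its gradient is bounded because $\Re z_1>0$. So we can fix a large $W$ and a smooth convex function $\eta$, with $\eta(s)=\max(0,s)$ for $|s|\ge W$, such that for all constants $c$
\begin{equation}\label{Eta}
0\le\ddb\,\eta(c\pm\log|z_1|)\le\omega/4.
\end{equation}
We will need negative functions $r$ on complex hyperbolic manifolds such that $\tau=-\log(-r)$ satisfies
\begin{equation}\label{Psh}
C_0^{-1}\omega\le\ddb\tau\le C_0\omega,\qquad |d\tau|_\omega\le C_0.
\end{equation}

\begin{lemma}\label{Rho}
There are constants $C_0$ and $L_0$ with the following property. For every $\xi\in\Xi$ there is a function $\rho$, which is a positive multiple of $r_V$ by a factor bounded away from zero, such that $\rho$ satisfies \eqref{Psh} on $V$ and
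$$
\rho=Q(z)/|z_1|\quad\text{for }|z_1|\ge L_0.
$$
The function is defined on a collar, except where $\zeta_1=0$ near $\xi$. On the rest of the collar, for $|z_1|\le 2L_0$ or away from the chart, the factor and its derivatives are bounded uniformly in $\xi$.
\end{lemma}

\begin{proof}
Near a boundary point of $\overline V$ we have $r_V=(|x|^2-1)e^g$ with $g$ smooth. Since $r_V$ is strictly plurisubharmonic and comes from a compact domain, it satisfies \eqref{Psh}. Near $\xi$ write $r_V=Q(z)|z_1|^{-2}e^{g(\zeta)}$, and put $s=\log|z_1|$. Let $\chi$ be a cutoff function equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. For large $s_0$ we define
$$
\rho=r_V\exp\big(s_0-g(0)+\eta(s-s_0)-\chi(s-s_0)(g-g(0))\big).
$$
This is a constant multiple of $r_V$ for $s<s_0-W$, and we extend it as such. For $s>s_0+W$ it equals $Q/|z_1|$. On $V$, the function $g-g(0)$ and its derivatives, measured by $\omega$, are $O(|z_1|^{-1/2})$. Hence \eqref{Psh} follows from \eqref{Eta}.
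\end{proof}

For small $\lambda>0$ put $V_\lambda=\{\rho<\lambda\}$. This is a thin collar, pinched at $\xi$ to the cone $\{Q<\lambda|z_1|\}$. The following proposition will be proved in Sections 6 and 7.

\begin{prop}\label{Model}
There are $\lambda_0,C>0$ such that for every $\xi\in\Xi$ there is an injective holomorphic map $\iota:V_{\lambda_0}\to\C^3$ with
$$
|\iota_1-z_1|\le C|z_1|^{1/2},\quad |\iota'-z'|\le C
\qquad\text{for }|z_1|\ge L_0,
$$
and $|\iota|\le C$ on the rest of $V_{\lambda_0}$.
\end{prop}

\section{Surgery and main results}

Let $\Gamma\subset\Gamma_1$ be as in Lemma \ref{Wide}, and let $N$ be the normal closure of $N_0$ in $\Gamma$. Put
$$
M=\B/\Gamma,\qquad X=\B/N.
$$
The set $\cC/F$ is embedded in $M$. A component of its preimage in a covering of $M$ will be called a \emph{core}. By \eqref{Sep}, distinct cores are at distance at least $R$. We call a core \emph{filled} if, as a covering of $\cC/F$, it corresponds to the subgroup $N_0$.

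We increase $C_0$, if necessary, so that it exceeds the absolute constants appearing in Section 8. Let $K$ be large in terms of $C_0$, and let $\epsilon_0$ be small in terms of $K$. Put
$$
\Pi=\{z\in\C^3:|z_1|<2K,\ |z'|^2<2K\}.
$$
Consider a complex manifold $Y$ with a smooth real function $r$ and a holomorphic covering map $Y^-=\{r<0\}\to X$. The metric $\omega$ lifts to $Y^-$. A \emph{box} is an injective holomorphic map $\kappa:\Pi\to Y$ that is a local isometry on $\Pi\cap\cS$ and satisfies
$$
r\circ\kappa=Qe^g,\qquad\|g\|_{C^2(\Pi)}\le\epsilon_0.
$$
Given $\theta>0$, we call $(Y,r)$ a \emph{stage} if the following hold.
\begin{itemize}
\item[(S1)] The function $r$ satisfies \eqref{Psh} on $Y^-$.
\item[(S2)] Every point $y$ with $-K\le r(y)\le4$ has the form $\kappa(t,0)$ for some box $\kappa$ and some real $t$.
\item[(S3)] Every core of $Y^-$ either lies in $\{r\ge-\theta\}$, or is filled and lies in $\{r<-1\}$.
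\end{itemize}
Thus the cores that are not yet filled are close to the boundary. The next proposition will be proved in Section 8.

\begin{prop}\label{Step}
There are positive constants $T,\theta,R,a,C$, depending only on $\Gamma_1$, $F$, and $N_0$, such that the following hold whenever $\Gamma$ satisfies \eqref{Sep}.
\begin{itemize}
\item[(a)] In suitable coordinates on $\B$, the pair $Y=\C^3$, $r=e^T(|x|^2-1)$ is a stage.
\item[(b)] For every stage $(Y,r)$ there is a stage $(\widehat Y,\hat r)$ that contains $\{r<-1\}$ as an open subset. On this subset $\hat r=e^Tr$, and the two maps to $X$ agree.
\item[(c)] There is an injective holomorphic map $h:\{\hat r<1\}\to\{r<1\}$ that moves each point $y$ with $r(y)<-C$ by at most $C|r(y)|^{-a}$ in the metric $\omega$.
\end{itemize}
\end{prop}

\begin{thm}\label{Bounded}
Let $N_0$ be any normal subgroup of $F$. If $\Gamma$ satisfies \eqref{Sep} with a sufficiently large $R$, then $X=\B/N$ is of bounded type.
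\end{thm}

\begin{proof}
Proposition \ref{Step} gives stages $(Y_k,r_k)$, $k\ge0$. The sets $D_k=\{r_k<-1\}$ form an increasing sequence. Let $X_\infty$ be a component of their union. It has a locally isometric map to $X$.

If $y\in D_k$, then $r_{k+j}(y)<-e^{jT}$. By (S1), the set $D_{k+j}$ contains the ball of radius $jT/C_0$ about $y$ in the complete manifold $Y_{k+j}^-$. Hence $X_\infty$ is complete, and so $X_\infty=\B/N'$ with $N'\subset N$. Every core of $X_\infty$ meets some $D_k$, so it is filled by (S3). This means that $N'$ contains $\gamma N_0\gamma^{-1}$ for all $\gamma\in\Gamma$. Therefore $N'=N$ and $X_\infty=X$.

We apply Proposition \ref{Limit} to the sets $D_k\cap X_\infty$ and $U_k=\{r_k<1\}$. The set $U_0$ is a ball in $\C^3$. By Proposition \ref{Step}(c), the maps $h_k:U_k\to U_{k-1}$ move the points of a compact subset of $X$ by $O(e^{-akT})$. The conclusion follows.
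\end{proof}

We now come to the main result.

\begin{thm}\label{Main}
Let $G$ be a finitely generated group. Then there are a bounded domain $D\subset\C^3$ and a subgroup $\widehat G\subset\Aut(D)$ of finite index such that $\widehat G$ divides $D$ and $G$ is isomorphic to a retract of $\widehat G$. The quotient $D/\widehat G$ is a compact quotient of the ball.
\end{thm}

\begin{proof}
Choose $m$ in Proposition \ref{Lattice} so large that $G\simeq F/N_0$ with $N_0\ne\{1\}$. By Lemma \ref{Wide} and Theorem \ref{Bounded}, we can choose $\Gamma$ so that $X$ is biholomorphic to a bounded domain $D$. The group $\widehat G=\Gamma/N$ divides $D$ with quotient $M$. The retraction $\Gamma\to F$ maps $N$ onto $N_0$. Hence $N\cap F=N_0$, and $\widehat G$ retracts onto $F/N_0$.

Finally, $\Aut(X)=\Gamma'/N$, where $\Gamma'$ is the normalizer of $N$ in $\Aut(\B)$. A nontrivial normal subgroup of a lattice has full limit set, so the centralizer of $N$ is trivial. The identity component of $\Gamma'$ centralizes the discrete group $N$. Hence $\Gamma'$ is discrete, and it contains $\Gamma$ with finite index.
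\end{proof}

\begin{cor}\label{Countable}
Every countable group embeds in a group that divides a bounded domain in $\C^3$. A dividing group can be non-linear and non-residually finite, can have unsolvable word problem, and need not be finitely presented.
\end{cor}

\begin{proof}
Every countable group embeds in a group with two generators \cite{HNN}. Linearity, residual finiteness, solvability of the word problem, and finite presentability all pass to retracts, and each of them fails for some finitely generated group.
\end{proof}

\begin{cor}\label{Continuum}
There is a compact quotient of $\B$ that is regularly covered by continuum many pairwise non-biholomorphic bounded domains.
\end{cor}

\begin{proof}
There are continuum many groups $G$ with two generators. The group $\Aut(D)$ in Theorem \ref{Main} is countable, so it contains only countably many of them. Hence we get continuum many inequivalent domains. They cover the countably many manifolds $\B/\Gamma$, where $\Gamma$ has finite index in $\Gamma_\mu$. Since the continuum is not a countable union of smaller sets, one of these manifolds is covered by continuum many.
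\end{proof}

It remains to prove Propositions \ref{Model} and \ref{Step}.

\section{Holomorphic functions on coverings of plane domains}

We first separate the sheets of $\pi:\widetilde S\to S$ with a quantitative bound. We allow ourselves to shrink the neighborhood $S$ finitely many times. Lemma \ref{Dbar} applies to $\widetilde S$, with $\psi$ the lift of a bounded strictly subharmonic defining function of $S$.

\begin{lemma}\label{Sheets}
Let $p_0\in\widetilde S$ lie over $(\overline\Delta\setminus\Lambda)/F$. There are bounded holomorphic maps $f=(f_1,f_2):\widetilde S\to\C^2$ and $e:\widetilde S\to\C\setminus\{0\}$ such that
$$
|f(p)-f(p')|\ge|e(p)|+|e(p')|
$$
whenever $p\ne p'$ and $\pi(p)=\pi(p')$. If $p$ is close to $p_0$, then the same inequality holds for $f_1$.
\end{lemma}

\begin{proof}
Put $|p|=d(p_0,p)$, and let $q$ be the growth exponent from Section 2. The form $\db d_{p_0}$ is a sum of bounded forms with supports of bounded diameter and bounded multiplicity. All of them are closed, since $\dim\widetilde S=1$. By Lemma \ref{Dbar}, the equation $\db u=\db d_{p_0}$ has a bounded solution. So $E=d_{p_0}-u$ is holomorphic, and $E(p)=|p|+O(1)$.

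Let $\{p_i\}$ be a fine uniformly discrete net. Let $\chi_i$ be a cutoff function that equals 1 near $p_i$ and is supported in a disc of fixed radius on the sheet of $p_i$. Solve $\db u_i=\db\chi_i/(\pi-\pi(p_i))$ by Lemma \ref{Dbar}, and put
$$
\phi_i=\chi_i-(\pi-\pi(p_i))u_i.
$$
Then $\phi_i$ is holomorphic, and $|\phi_i(p)|\le Ce^{-3q\,d(p,p_i)}$ with $C$ independent of the net. It equals 1 at $p_i$ and 0 at the other points of the same fiber. If the net is fine enough, then by the Cauchy estimates every $p$ has an index $i$, with $p_i$ near $p$, such that $|\phi_i(p)-1|<1/4$ and $|\phi_i|<1/4$ on the rest of the fiber of $p$.

Let $c_i$ be independent random vectors, uniformly distributed in the unit ball of $\C^2$. Put
$$
f=\sum_ic_ie^{-q|p_i|}\phi_i,\qquad f(\infty)=0.
$$
Then $f(p)=O(e^{-q|p|})$. Let $|p|=m$, and let $p'$ be either $\infty$ or another point of the fiber of $p$. By conditioning on all coefficients but one, we see that $|f(p)-f(p')|<te^{-qm}$ has probability $O(t^4)$.

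The pairs $(p,p')$ with $|p|=m$ and either $m\le|p'|\le6m$ or $p'=\infty$ are covered by $O(e^{7qm})$ discs of fixed radius, parametrized by $\pi(p)$. On each disc, the derivative of $f(p)-f(p')$ is $O(e^{-qm})$. A $t$-net in a disc has $O(t^{-2})$ points. Hence the probability that $|f(p)-f(p')|<te^{-qm}$ for some such pair is $O(e^{7qm}t^2)$.

We take $t=e^{-4qm}$ and apply the Borel--Cantelli lemma. Almost surely, $|f(p)-f(p')|\ge e^{-5qm}$ for all these pairs once $m$ is large. Letting $t\to0$ on a single disc, we also see that almost surely $f(p)\ne f(p')$ for all pairs. We fix such an $f$. For $|p'|>6m$ we have $f(p')=O(e^{-6qm})$, so these pairs are controlled by the pair $(p,\infty)$. The bounded values of $m$ are handled by compactness, since $f(p')\to0$ as $|p'|\to\infty$. Thus
$$
|f(p)-f(p')|\ge c\,e^{-5q\min(|p|,|p'|)},\qquad c>0.
$$
The vectors $f(p_0)-f(p')$ are nonzero and can accumulate only at $f(p_0)\ne0$. After a unitary change of coordinates in $\C^2$, their first components are bounded away from zero. By the Cauchy estimates this remains true for $p$ near $p_0$. We let $e$ be a small multiple of $\exp(-5qE)$.
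\end{proof}

\section{Exposing a boundary point}

Put $\|\zeta\|=|\zeta_1|^{1/2}+|\zeta'|$.

\begin{lemma}\label{Expose}
For every $\xi\in\Xi$ there is a bounded injective holomorphic map $y=(y_1,y')$ from a collar of $V$ to $\C^3$ such that
\begin{equation}\label{Jet}
y_1=\zeta_1+O(\|\zeta\|^3),\qquad y'=\zeta'+O(\|\zeta\|^2)
\end{equation}
at $\xi$, and $|y_1|$ is bounded away from zero on $\overline V$ outside every neighborhood of $\xi$.
\end{lemma}

\begin{proof}
We choose unitary coordinates $x$ in which $\Delta=\{x_2=x_3=0\}$ and $x_3(\xi)=0$. Then $\zeta_1$ depends only on $x_1$ and $x_2$. Let $(p,w)$ be the coordinates on $\widetilde S\times\C^2$, and let $p_0$ be the projection of $\xi$. Near $\xi$ we have $w=B(x_1)(x_2,x_3)$ with an invertible matrix $B$. We change the trivialization over $S$ by an invertible constant matrix times the exponential of a linear function of $\pi$, so that $B=I+O((x_1-x_1(\xi))^2)$.

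Take $f$ and $e$ from Lemma \ref{Sheets}, and multiply $e$ by a small constant. Then
$$
(\Psi_1,\Psi_2)=(\pi,\ f_1+ew_1)
$$
is, up to $O(|\zeta|^3)$, a locally biholomorphic function of $(x_1,x_2)$ near $\xi$. Hence $\zeta_1=J(\Psi_1,\Psi_2)+O(|\zeta|^3)$ for a holomorphic germ $J$ with $dJ\ne0$. Let $(u,v)$ be affine coordinates in $\C^2$, centered at the image of $\xi$, with $du=dJ$ there. We regard them as functions of $(\Psi_1,\Psi_2)$. Then $u=O(\|\zeta\|^2)$, and for a suitable constant $c$,
$$
\ell=u+cv^2=\zeta_1+O(\|\zeta\|^3).
$$
The functions $\ell$ and $v$ are defined on the whole collar and do not depend on $w_2$. Together they determine $\Psi_1$ and $\Psi_2$.

On $\overline V$ near $\xi$ we have $\Re\zeta_1\ge|\zeta'|^2$, so $\ell=\zeta_1(1+o(1))$. Let $\chi$ be a cutoff function equal to 1 near $\xi$. We choose its support so small that $\ell\ne0$ and $|\arg\ell|<2\pi/3$ on $\overline V\cap{\rm supp}\,\chi\setminus\{\xi\}$, and so that the last assertion of Lemma \ref{Sheets} holds on it. The form $\db\chi/(e\ell)$ is smooth on a thin collar. Lemma \ref{Dbar} gives a meromorphic function $m$ there such that $m-\chi/(e\ell)$ is smooth and bounded. Since $e\ell$ does not depend on $w_2$, the derivative $\partial m/\partial w_2$ is bounded on a thinner collar. For small $\epsilon>0$ put
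$$
\Psi_3=f_2+e(w_2+\epsilon m).
$$

We claim that $\Psi=(\Psi_1,\Psi_2,\Psi_3)$ is injective on a thin collar, off the poles of $m$. Let $(p,w)$ and $(p',w')$ have the same image. Then $\pi(p)=\pi(p')$. Suppose $p\ne p'$. If one of the two points lies in ${\rm supp}\,\chi$, then the inequality for $f_1$ shows that the values of $\Psi_2$ differ. Otherwise $|\epsilon m|\le1$ at both points, and the inequality for $f$ shows that the values of $(\Psi_2,\Psi_3)$ differ. So $p=p'$, and then $w_1=w_1'$. The fibers of $\overline V$ are convex, so the segment from $w$ to $w'$ lies in a slightly larger collar. It contains no poles, because $\ell$ is constant on it and $\ell\ne0$ on ${\rm supp}\,d\chi$. Since $|\epsilon\,\partial m/\partial w_2|<1/2$, we get $w_2=w_2'$. The claim follows.

We have $\Psi_3=\epsilon\chi/\ell+O(1)$. By the bound on $\arg\ell$, for a large constant $c'>0$ the function
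$$
U=(\Psi_3+c')/\epsilon
$$
is bounded away from zero on $\overline V$ and on the part of the collar outside ${\rm supp}\,\chi$. Near $\xi$ we have $U=1/\ell+k$, where $k$ is holomorphic and $\partial k/\partial w_2\ne0$. So $1/U$ is holomorphic and bounded on a thin collar, and there we define
$$
y=\big(1/U,\ v,\ U(\ell U-1)-k(\xi)\big).
$$
Near $\xi$ this map equals
$$
\Big(\frac{\ell}{1+\ell k},\ v,\ k(1+\ell k)-k(\xi)\Big),
$$
and $(\ell,v,k)$ are local coordinates. Thus $y$ is holomorphic and bounded on the collar, and is biholomorphic near $\xi$.

Where $y_1\ne0$, the map $y$ determines $U$, $v$, and $\ell$, hence $\Psi$. In a thin collar, $y_1$ vanishes only near $\xi$. Therefore $y$ is injective. Outside a neighborhood of $\xi$ in $\overline V$, the function $U$ is bounded, so $|y_1|$ is bounded below. Finally, $y_1=\ell+O(\ell^2)$, and a linear change of $y'$ gives \eqref{Jet}.
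\end{proof}

\begin{proof}[Proof of Proposition \ref{Model}]
Put $\iota=(1/y_1,y'/y_1)$. For $\lambda_0\le1$, on the cone $\{Q<\lambda_0|z_1|\}$ we have $|\zeta'|^2\le2|\zeta_1|$. So in a fixed small neighborhood of $\xi$ in $V_{\lambda_0}$, \eqref{Jet} gives
$$
y_1=\zeta_1(1+O(|\zeta_1|^{1/2}))\ne0,\qquad y'=\zeta'+O(|\zeta_1|).
$$
This yields the required estimates there. Outside this neighborhood $|y_1|$ is bounded below on $\overline V$, and by the Cauchy estimates also on $V_{\lambda_0}$ for small $\lambda_0$. So $\iota$ is bounded there. Clearly $\iota$ is injective.

We have to show that the constants can be chosen independent of $\xi$. By compactness of $\Xi$, it suffices to consider points $\tilde\xi$ near a given $\xi$. Let $\tilde\zeta$ be the chart at $\tilde\xi$, chosen to depend continuously on $\tilde\xi$. Write $y=\varphi(\zeta)$ near $\xi$. Let $P$ be the Taylor polynomial of degree two of $\varphi\circ\tilde\zeta\circ y^{-1}$ at the point $y(\tilde\xi)$. Then $P$ tends to the identity as $\tilde\xi\to\xi$. Since $y$ is bounded, $\tilde y=P\circ y$ is injective on the same collar and uniformly close to $y$. Moreover, $\tilde y=\varphi(\tilde\zeta)+O(|\tilde\zeta|^3)$, so $\tilde y$ satisfies \eqref{Jet} at $\tilde\xi$ with uniform constants. Hence the above argument applies to $\tilde y$ with a uniform neighborhood and uniform $\lambda_0$ and $C$.
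\end{proof}

\section{The surgery step}

We now prove Proposition \ref{Step}. The constants are chosen in the following order: $\lambda$ small, $T$ large, $\theta$ small, $R$ large. Each may depend on the preceding ones. We require $5K\lambda<\lambda_0$ and $10\lambda<e^{-W}$, and we put $L=e^W/\lambda$.

\begin{lemma}\label{Regular}
Let $(Y,r)$ be a stage and $\psi=-\log(5-r)$. Then $(\{r<5\},\psi)$ is $A$-regular up to level $0$, where $A$ depends only on $C_0$, $K$, and $\Gamma_1$. On $\{r\le-K\}$, the metric $\ddb\psi$ is uniformly equivalent to $\omega$.
\end{lemma}

\begin{proof}
On $Y^-$ put $\tau=-\log(-r)$ and $\vartheta=|r|/(5+|r|)$. Then $d\psi=\vartheta\,d\tau$ and
$$
\ddb\psi=\vartheta\big(\ddb\tau-(1-\vartheta)\,i\partial\tau\wedge\db\tau\big).
$$
Since $K$ is large, this form is equivalent to $\omega$ for $r\le-K/2$, by (S1). The injectivity radius of $Y^-$ is at least that of $\B/\Gamma_1$, so we have the required charts on $\{r\le-K\}$. Near a point with $-K\le r\le4$ we use the box from (S2). In it, $\psi$ is $C^2$-close to the strictly plurisubharmonic function $-\log(5-Q)$.
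\end{proof}

We next explain how to produce boxes. Suppose $r=Qe^G$ in coordinates $Z$ in which the hyperbolic metric is that of $\cS$. Let $Z^0$ be a point with $-K\le r(Z^0)\le4$. Put $t=-Q(Z^0)$, $b=Z^0-(t,0)$, $s=e^{-G(b)}$, and
$$
\kappa(z)=\big(b_1+sz_1+2\sqrt s\,z'\cdot\overline{b'},\ b'+\sqrt s\,z'\big).
$$
Since $Q(b)=0$, we have
$$
Z^0=\kappa(t/s,0),\qquad r\circ\kappa=Q\exp(G\circ\kappa-G(b)).
$$
So $\kappa$ is a box if it is defined on $\Pi$ and the error $G\circ\kappa-G(b)$ is small in $C^2(\Pi)$. This happens in two cases.
\begin{itemize}
\item[(i)] The point $b$ stays bounded, $G$ is a constant plus a function bounded in $C^2$, and $s$ is small. Then the error is $O(\sqrt s)$.
\item[(ii)] $G$ is a function of $\log|Z_1|$ with bounded first and second derivatives, and $e^{-G}\le\lambda|Z_1|$. Then $s=O(\lambda|b_1|)$ and $|b'|^2\le|b_1|$. Hence $\kappa_1/b_1=1+O(\sqrt\lambda)$ in $C^2(\Pi)$, and the error is $O(\sqrt\lambda)$.
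\end{itemize}

\begin{proof}[Proof of Proposition \ref{Step}(a)]
Take the origin of $\B$ at distance $R/2$ from $\cC$. By \eqref{Sep}, its distance from every core is at least $R/2$. So $e^T(|x|^2-1)\ge-\theta$ on all cores if $R$ is large, which gives (S3). Condition (S1) is clear, and (S2) follows from (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Step}(b)]
A \emph{site} is a core of $Y^-$ that lies in $\{r\ge-\theta\}$ but not in $\{r\ge-\theta e^{-T}\}$. We will replace a neighborhood of each site by a copy of $V_{5K\lambda}$.

\smallskip
\emph{Coordinates at a site.}
Let $P$ be a site. Take $y\in P$ with $r(y)<-\theta e^{-T}$, and a box $\kappa$ with $y=\kappa(t,0)$. The map $\Pi\cap\cS\to X$ extends to a covering $\cS\to X$. So there is a holomorphic isometry $\gamma:\B\to\cS$, compatible with the projections to $M$, such that $(t,0)\in\gamma\cC$. On $\gamma\cC\cap\Pi$ we have $-Q\le2\theta$. A geodesic segment that starts at $(t,0)$ and stays in $\{-Q\le2\theta\}$ stays in $\{|z_1|\le C\theta\}$. Since $\gamma\cC$ is convex, it lies in this set, and $P=\kappa(\gamma\cC)$.

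In particular $\xi=\gamma^{-1}(\infty)\notin\Lambda$. After composing $\gamma$ with an element of $F$, we have $\xi\in\Xi$. Then $\gamma=H\circ\delta_{\sigma'}\circ z^\xi$, where $H$ preserves $Q$. The sets $z^\xi(\cC)$ are uniformly bounded, and the supremum of $-Q$ on them is bounded away from zero. Hence $c\theta e^{-T}\le\sigma'\le C\theta$, and $H(0)$ is close to 0.

We introduce coordinates $Z$ near $P$ by the map $\kappa\circ H\circ\delta_s$, where $s=e^{-T-g(H(0))}$ and $g$ is the error of the box $\kappa$. Then
\begin{equation}\label{Site}
e^Tr=Q(Z)e^{g_P},\qquad P=\delta_\sigma z^\xi(\cC),\qquad c\theta\le\sigma\le C\theta e^T.
\end{equation}
Here $|g_P|\le2\epsilon_0$, and $g_P=O(e^{-T/2})$ in $C^2$ on bounded sets. Since $\theta$ is chosen after $T$, the number $\sigma$ is as small as we please.

Let $U_P$ be the ball about $y$, of a small fixed radius in the metric $\ddb\psi$. If $U_P$ meets $U_{P'}$, then $P'$ lies in the box of $P$. Two points of $\Pi\cap\cS$ with $-Q\ge\theta e^{-T}/2$ are at hyperbolic distance at most $C(\theta,T)<R$. Hence the balls $U_P$ are pairwise disjoint. We call
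$$
\{|Z_1|\le2L,\ |Z'|^2\le4L\}
$$
the \emph{zone} of $P$. Its diameter tends to zero as $T\to\infty$. So it lies well inside $U_P$ and in $\{|r|<1\}$.

\smallskip
\emph{The new manifold.}
We remove from each zone the part $\{|Z_1|\le1\}$, which contains the site. Let $\chi$ be a cutoff function equal to 0 on $[0,1]$ and to 1 on $[3/2,\infty)$. We put $\hat r=e^Tr$ outside the zones, and
\begin{equation}\label{Outer}
\hat r=Q(Z)\exp\big(\eta(-\log(\lambda|Z_1|))+\chi(|Z_1|/L)\,g_P\big)
\end{equation}
on the rest of each zone. The two formulas agree for $|Z_1|\ge3L/2$. Where $|Z'|^2=4L$, both give values greater than $5K$. So $O=\{\hat r<5K\}$ is an open subset of $\{r<1\}$, and $\hat r$ is smooth on it. For $|Z_1|\le10$ we have
\begin{equation}\label{Neck}
\hat r=\frac{Q(Z)}{\lambda|Z_1|}.
\end{equation}

For each site take a copy of $V_{5K\lambda}$, formed with the corresponding point $\xi$. On the part $\{|z_1|\ge L_0\}$ we use the coordinates $Z=\delta_\sigma z$. Let $I_P$ be this copy with the part $\{|Z_1|\ge8\}$ removed, and put $\hat r=\rho/\lambda$ on it. The function $Q/|z_1|$ is invariant under dilations, so \eqref{Neck} holds on $I_P$ for $|Z_1|\ge\sigma L_0$. We define $\widehat Y$ by gluing each $I_P$ to $O$ along
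$$
\{1<|Z_1|<8,\ Q(Z)<5K\lambda|Z_1|\}.
$$
The result is a Hausdorff complex manifold with a smooth function $\hat r$. It contains $\{r<-1\}$, and $\hat r=e^Tr$ there.

The composition of $\gamma$ with $\cS\to X$ is the projection $\B\to X$ followed by a deck transformation of $X\to M$. It factors through $V$ because $N_0\subset N$. Hence the map to $X$ extends from $O\cap Y^-$ to a local isometry $\widehat Y^-\to X$. The function $\log|Z_1|$ is Lipschitz in the metric $\omega$. So there is a fixed radius such that every ball of this radius in $\widehat Y^-$ is a ball in $Y^-$ or in $V$. Thus $\widehat Y^-$ is complete, and it covers $X$.

\smallskip
\emph{Condition} (S1).
Outside the zones it is inherited from $Y$. On $I_P$ it holds by Lemma \ref{Rho}. In a zone it follows from \eqref{Outer}, \eqref{Eta}, and the $C^2$-smallness of $g_P$.

\smallskip
\emph{Condition} (S2).
Let $-K\le\hat r(y)\le4$. If $y\in O$ is outside all the balls $U_P$, we rescale an old box using (i). The new box has diameter $O(e^{-T/2})$ in $Y$, so it misses the zones.

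If $y\in O\cap U_P$ and $|Z_1|\ge3$, we use \eqref{Outer}, which holds throughout $O\cap U_P$. Since $\eta(s)\ge s$, the first term of the exponent falls under (ii). The second term contributes $O(\sqrt\lambda)+O(e^{-T/2})$ to the error, by the computations in (ii) and (i).

If $y\in I_P$ and $2\sigma L_0\le|Z_1|\le3$, we use \eqref{Neck} and (ii). On the rest of $I_P$, the function $\rho$ is a uniformly smooth defining function of $V$. There we use (i) in local Siegel coordinates, with $s=O(\lambda)$.

In all cases the error is at most $\epsilon_0$. Since $Q<4K$ on $\Pi$, the box lies in $\{\hat r<5K\}$.

\smallskip
\emph{Condition} (S3).
The set $\cC/N_0\subset I_P$ is a filled core. On it $\hat r\le-c/\lambda<-1$. Let now $y$ be a point of some core of $\widehat Y^-$ with $\hat r(y)<-\theta$.

If $y\in I_P$, then $y$ lies within distance $C(\lambda,T,\theta)<R$ of $\cC/N_0$ in $V$. Indeed, $-r_V(y)$ is bounded below by \eqref{Site} and Lemma \ref{Rho}, and $\overline V$ covers a compact set. Hence $y\in\cC/N_0$.

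If $y\in O$ were in the zone of $P$, then it would lie within distance $C(\lambda,T,\theta)<R$ of $P$ in $Y^-$. Then $y$ would belong to $P$, which has been removed.

In the remaining case $r(y)<-\theta e^{-T}$, and the core of $Y^-$ through $y$ is not a site. So it is filled and lies in $\{r<-1\}$, where the surgery changes nothing.

Thus $(\widehat Y,\hat r)$ is a stage.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Step}(c)]
We map $O$ to $Y$ by the inclusion. We map $I_P$ into the zone of $P$ by $Z=\delta_\sigma\circ\iota$, and denote this map by $\Phi$. By Proposition \ref{Model},
\begin{equation}\label{Close}
\Phi=Z+O(\sqrt\sigma)\quad\text{for }\sigma L_0\le|Z_1|<8,
\end{equation}
and $\Phi=O(\sqrt\sigma)$ on the rest of $I_P$.

We apply Proposition \ref{Split} to $\widehat Y$ with $\hat\psi=-\log(5-\hat r)$. For $0\le t\le1$, let $O^t$ be the set $O\cap\{\hat r<1+t\}$ with the parts $\{|Z_1|\le3-t\}$ removed. Let $I^t$ be the union of the sets $I_P\cap\{\hat r<1+t\}$ with the parts $\{|Z_1|\ge6+t\}$ removed. Take a cutoff function that changes from 0 to 1 as $|Z_1|$ goes from 4 to 5.

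Every component of $O^1\cap I^1$ is the same bounded set
$$
\{2<|Z_1|<7,\ Q(Z)<2\lambda|Z_1|\},
$$
on which $\hat r$ is given by \eqref{Neck}. Together with Lemma \ref{Regular}, this shows that the hypotheses of Proposition \ref{Split} hold with a constant that depends on $\lambda$ but not on $T$, $\theta$, or $R$. By \eqref{Site} and \eqref{Close}, the difference $\Phi-Z$ is as small as required if $\theta$ is small. We obtain $\alpha$ and $\beta$, and define
$$
h=\alpha\ \text{ on }O^0,\qquad h=\Phi\circ\beta\ \text{ on }I^0.
$$
This is a holomorphic map from $\{\hat r<1\}$ to $\{r<1\}$.

The map $h$ is injective on $O^0$. It is injective on $I^0$, because $\iota$ is injective and the zones are disjoint. It takes $I^0\setminus O^0$ into the parts $\{|Z_1|<4\}$ of the zones, and it takes $O^0\setminus I^0$ outside these parts. Hence $h$ is injective.

Finally, if $r(y)<-K$, then $y\in O^0$, and $h$ moves $y$ by at most
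$$
Ce^{a\hat\psi(y)}\le C|r(y)|^{-a}.
$$
By Lemma \ref{Regular}, the same bound holds in the metric $\omega$ when $|r(y)|$ is large. This completes the proof.
\end{proof}

\end{document}
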